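\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsthm}

\newcommand\BBA{{\mathbb A}}
\newcommand\BBC{{\mathbb C}}
\newcommand\BBP{{\mathbb P}}
\newcommand\BBQ{{\mathbb Q}}
\newcommand\BBR{{\mathbb R}}
\newcommand\BBZ{{\mathbb Z}}
\newcommand\CA{{\mathcal A}}
\newcommand\CB{{\mathcal B}}
\newcommand\CE{{\mathcal E}}
\newcommand\CG{{\mathcal G}}
\newcommand\CK{{\mathcal K}}
\newcommand\CM{{\mathcal M}}
\newcommand\CO{{\mathcal O}}
\newcommand\CT{{\mathcal T}}
\newcommand\CZ{{\mathcal Z}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
\newcommand\bi{{\mathbf i}}
\newcommand\ch{\operatorname{ch}}
\newcommand\cyc{\operatorname{cyc}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\inverse{^{-1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
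\newtheorem{proposition}[equation]{Proposition}

\subjclass[2020]{Primary 17B37; Secondary 14M15, 20G05}

\begin{document}

\title[Zastava fibres and the dual canonical basis]
{Homology of zastava fibres\\ and\\ the dual canonical basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a maximal unipotent subgroup of a complex, simple algebraic
group of type $A$, $D$, or $E$. We show that every element of the dual
canonical basis of $\BBC[N]$ is a linear combination of elements of the
Mirkovi\'c--Vilonen basis with non-negative integer coefficients. The
coefficients are the multiplicities of an explicit coherent sheaf.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected, simple, complex algebraic group of type
$A$, $D$, or $E$, and let $N$ be a maximal unipotent subgroup of $G$. We
consider two bases of $\BBC[N]$ that come from geometry. The first is
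Lusztig's \emph{dual canonical basis}. Its elements $b_L$ are the
characters of the simple modules $L$ of the Khovanov--Lauda--Rouquier
(KLR) algebras, which are the convolution algebras of the Steinberg
varieties of a Dynkin quiver \cite{Ro, VV}. The second is the
\emph{Mirkovi\'c--Vilonen (MV) basis} \cite{MV, BKK}. Its elements $b_Y$
are the fundamental classes of certain subvarieties $Y$ of the affine
Grassmannian of the Langlands dual group.

The two bases have the same crystal and the transition matrix between
them is unitriangular, but they differ already in types $D_4$ and $A_5$
\cite{BKK}. Leroux-Lapierre has conjectured that the coefficients of
$b_L$ in the MV basis are multiplicities in characteristic cycles of
modules for truncated shifted Yangians, and so are non-negative
integers (see \cite{LL} and the discussion in \cite{typeA}). Using the
equivalence of categories in \cite{KTWWY}, he proved the resulting
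identity between equivariant multiplicities. That identity does not
determine the coefficients. Non-negativity was recently proved in type
$A$ by means of characteristic cycles of Schubert varieties
\cite[Theorem 5.12]{typeA}. To our knowledge it has remained open in
types $D$ and $E$.

In this paper we prove non-negativity in all simply laced types, by a
uniform argument. The MV cycles of weight $\nu$ are the components of
the central fibre of the open zastava space $Z^\nu$. To each
finite-dimensional, graded module $L$ of the KLR algebra $R_\nu$ we
attach a coherent sheaf $\CM(L)$ on $Z^\nu$, supported on this fibre. We
show in Theorem \ref{main} that
\[
b_L=\sum_Y m_Y(L)\, b_Y,
\]
where $m_Y(L)$ is the length of $\CM(L)$ at the generic point of $Y$.

Our method is modelled on the computation by Douglass and R\"ohrle
\cite{DR} of the Borel--Moore homology of the Steinberg variety, which
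extends an argument in \cite[\S3.4]{CG}. They place the Steinberg
variety in a family over a line. Away from the origin the relevant
cycles are graphs and convolution is easy to compute, and specialization
carries the answer back to the origin. The passage to the special fibre
is controlled by a filtration with explicit leading terms. Here the
parameter on the line separates the supports of two KLR modules. Away
from the origin their convolution product becomes a tensor product, and
the fibre of the zastava space becomes a product of two smaller fibres. A
leading term argument shows that the family of sheaves is flat, so
specialization shows that $L\mapsto \sum m_Y(L)b_Y$ is multiplicative.
One further property of the supports then forces this map to send $L$ to
$b_L$.

The sheaves $\CM(L)$ have several antecedents. The description of
$Z^\nu$ that we use is the one behind its identification with a Coulomb
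branch by Braverman, Finkelberg, and Nakajima \cite{BFN}. The bimodule
that defines $\CM(L)$ is an algebraic version of one that occurs in
Webster's extended Coulomb category and his cylindrical KLR algebras
\cite{We1, We2}. We define it by conditions along hyperplanes, in the
manner of Ginzburg, Kapranov, and Vasserot \cite{GKV}. Related sheaves,
attached to modules for preprojective algebras, are considered in
\cite{BKK, HKW}. We prove everything that we need about the bimodule
directly. We do not use Yangians, and we do not show that the numbers
$m_Y(L)$ agree with the characteristic cycle multiplicities in
Leroux-Lapierre's conjecture. Nor do we treat groups that are not simply
laced.

In \S2 we recall the two bases, state three results about the sheaves
$\CM(L)$, and deduce the main theorem from them. The bimodule is
constructed in \S3. In \S4 we prove exactness and carry out the
specialization argument, and in \S5 we study supports. Four elementary
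lemmas are collected in an appendix.

Throughout, $\otimes=\otimes_\BBC$, and $H_i(X)$ is the Borel--Moore
homology of $X$ with complex coefficients. A \emph{module} for a KLR
algebra is a finite-dimensional, graded, right module, unless we say
otherwise.

\section{Preliminaries and Statement of Results}

Let $I$ be the set of vertices of the Dynkin diagram of $G$, and fix an
orientation of the diagram. Let $\alpha_i$ be the simple roots and $e_i$
the Chevalley generators of $\fn=\operatorname{Lie}(N)$. The letter $\nu$
denotes a sum $\sum\nu_i\alpha_i$ with non-negative integer coefficients,
$n=\sum\nu_i$ is its height, and $I^\nu$ is the set of words
$\bi=(i_1,\dots,i_n)$ in which each $i$ occurs $\nu_i$ times. We have
$\BBC[N]=\bigoplus_\nu\BBC[N]_\nu$, where $\BBC[N]_\nu$ is dual to
$U(\fn)_\nu$. Define a derivation $\partial_i$ of $\BBC[N]$ by
\[
(\partial_if)(g)=\tfrac{d}{d\epsilon}f(\exp(\epsilon e_i)g)\big|_{\epsilon=0},
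\]
and let $\zeta_i$ be the element of $\BBC[N]_{\alpha_i}$ with
$\partial_i\zeta_i=1$.

We first recall the KLR algebras. For $i$ and $j$ in $I$, set
\[
h_{ij}(t)=\begin{cases} t\inverse&\text{if $i=j$,}\\
t&\text{if there is an arrow $i\to j$,}\\ 1&\text{otherwise.}\end{cases}
\]
Let $P=\BBC[x_1,\dots,x_n]$ and let $K$ be its field of fractions. The
symmetric group $S_n$, with simple transpositions $s_k$, acts on the ring
$\bigoplus_{\bi\in I^\nu}Ke(\bi)$ by permuting the variables and the
letters of the words. The \emph{KLR algebra} $R_\nu$ is the subalgebra of
the smash product $\big(\bigoplus_\bi Ke(\bi)\big)\#S_n$ generated by the
idempotents $e(\bi)$, the variables $x_k$, and the elements
\begin{equation}\label{psi}
\psi_k=\sum_{\bi}(s_k+\delta_{i_k,i_{k+1}})\,
h_{i_ki_{k+1}}(x_k-x_{k+1})\,e(\bi),\qquad 1\le k<n.
\end{equation}
It is graded, with $x_k$ in degree two. Its centre is
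$\CO_\nu=\big(\bigoplus_\bi Pe(\bi)\big)^{S_n}$, the coordinate ring of
the space $\BBA^\nu=\prod_i\BBA^{\nu_i}/S_{\nu_i}$ of coloured divisors on
the line. Let $e(i*)$ be the sum of the $e(\bi)$ with $i_1=i$.

If $\nu=\nu'+\nu''$, let $e_{\nu',\nu''}$ be the sum of the
$e(\bi'\bi'')$ with $\bi'$ in $I^{\nu'}$ and $\bi''$ in $I^{\nu''}$. Then
$e_{\nu',\nu''}R_\nu$ is free of finite rank over
$R_{\nu'}\otimes R_{\nu''}$, and the \emph{convolution product} of modules
is
\[
L'\circ L''=(L'\otimes L'')\otimes_{R_{\nu'}\otimes R_{\nu''}}
e_{\nu',\nu''}R_\nu .
\]
Let $\CK_\nu$ be the complexified Grothendieck group of $R_\nu$-modules,
with shifts of grading identified. Convolution makes
$\CK=\bigoplus_\nu\CK_\nu$ an algebra. Parts (a), (b), and (c) of the
next theorem are proved in \cite{KL}, in \cite{Ro, VV} together with
\cite[\S14.3]{Lu}, and in \cite{McN}, respectively.

\begin{theorem}\label{klr}
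\leavevmode
\begin{enumerate}
\item[(a)] There is an algebra isomorphism $\ch\colon\CK\to\BBC[N]$,
$[L]\mapsto b_L$, such that
$\langle e_{i_1}\dotsm e_{i_n},b_L\rangle=\dim Le(\bi)$.
\item[(b)] The elements $b_L$ with $L$ simple form the dual canonical
basis. Those with $Le(i*)=0$ span the kernel of $\partial_i$.
\item[(c)] Every $R_\nu$-module has a resolution of length at most $n$ by
finitely generated, projective, right $R_\nu$-modules.
\end{enumerate}
\end{theorem}

Next we recall the MV basis. Let $\check G$ be the dual group, with
opposite Borel subgroups $\check B_\pm$ and unipotent radicals
$\check N_\pm$. Let $\Gr=\check G((t))/\check G[[t]]$, with base point
$o$. For a weight $\mu$ of $G$ put $S^\mu_\pm=\check N_\pm((t))t^\mu o$,
and for a dominant weight $\lambda$ put
$\Gr^\lambda=\check G[[t]]t^\lambda o$. The variety
\[
F^\nu=S^0_+\cap S^{-\nu}_-
\]
has pure dimension $n$. We call its irreducible components the \emph{MV
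cycles} of weight $\nu$. Their classes form a basis of $H_{2n}(F^\nu)$.

Suppose that $Y$ is an MV cycle and
$t^\lambda Y\subseteq\overline{\Gr^\lambda}$. The geometric Satake
correspondence \cite{MV} attaches to $t^\lambda Y$ a vector
$v_{Y,\lambda}$ in the simple $G$-module $V(\lambda)$. Let $v_\lambda^*$
be the coordinate function of the highest weight vector. The function
\begin{equation}\label{bY}
b_Y(g)=\langle v_\lambda^*,\,g\cdot v_{Y,\lambda}\rangle
\end{equation}
on $N$ does not depend on $\lambda$, and these functions form the MV
basis \cite[\S6]{BKK}. As in \cite{BKK}, the $e_i$ are the generators
provided by the Satake correspondence.

The \emph{open zastava space} $Z^\nu$ is the variety of maps of degree
$\nu$ from $\BBP^1$ to $\check B_-\backslash\check G$ that send $\infty$
to the identity coset. Using the open cell, we view a point of $Z^\nu$ as
a rational map $\phi$ from $\BBP^1$ to $\check N_+$ with
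$\phi(\infty)=1$. Pulling back the Schubert divisors defines
$\pi\colon Z^\nu\to\BBA^\nu$. Let $\chi_i\colon\check N_+\to\BBC$ be the
coordinate for the $i$th simple root, so that $\chi_i(\phi)$ is a rational
function of $t$. We use the following standard facts (see
\cite{FM, BFGM, BDF}).
\begin{itemize}
\item $Z^\nu$ is a smooth, affine variety of dimension $2n$, and $\pi$ is
flat. The rule $\phi\mapsto\phi o$ identifies the reduced fibre
$\pi\inverse(0)$ with $F^\nu$.
\item (Factorization.) Over the set of pairs in
$\BBA^{\nu'}\times\BBA^{\nu''}$ with disjoint supports, the pull-back of
$Z^{\nu'+\nu''}$ is isomorphic to $Z^{\nu'}\times Z^{\nu''}$. Here $\phi$
corresponds to $(\phi',\phi'')$ if, at each point $x$ of either divisor,
it has the same class in $\check N_+((t-x))/\check N_+[[t-x]]$ as $\phi'$
or $\phi''$, respectively. In particular,
$\chi_i(\phi)=\chi_i(\phi')+\chi_i(\phi'')$.
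\end{itemize}
We write $\CA_\nu=\BBC[Z^\nu]$. This is an $\CO_\nu$-algebra by means of
$\pi$.

For $\nu=\nu'+\nu''$ consider the family
\[
\CZ=\{\,(\phi,s)\in Z^\nu\times\BBC\mid
\pi(\phi)=\nu'\cdot 0+\nu''\cdot s\,\}.
\]
Its fibre at $s=0$ is $F^\nu$. Factorization and translation by $s$
identify the complement $\CZ^*$ of this fibre with
$F^{\nu'}\times F^{\nu''}\times\BBC^*$. Thus there is a specialization map
\[
\lim\colon H_{2n+2}(\CZ^*)\longrightarrow H_{2n}(F^\nu).
\]
It sends the class of a component of $\CZ^*$ to the divisor of $s$ on the
closure of that component. Define
$[Y']*[Y'']=\lim\,[Y'\times Y''\times\BBC^*]$.

\begin{theorem}[{\cite[\S6 and Theorem 7.11]{BKK}}]\label{bkk}
The rule $[Y]\mapsto b_Y$ defines an algebra isomorphism
\[
\beta\colon\Big(\bigoplus_\nu H_{2n}(F^\nu),\,*\Big)\longrightarrow\BBC[N],
\]
and $\beta[F^{\alpha_i}]=\zeta_i$.
\end{theorem}

In \cite{BKK} the limit is taken in the Beilinson--Drinfeld Grassmannian.
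The family $\CZ$ is the intersection of two relative semi-infinite orbits
there (see \cite[\S2]{BFGM}). It is locally closed and contains the
generic points of all the cycles involved, so it gives the same
multiplicities.

We can now state our results. The first is proved in \S3.

\begin{theorem}\label{bimod}
For each $\nu$ there is a left $R_\nu$-module $\CT_\nu$ with a commuting
action of $\CA_\nu$, the two actions of $\CO_\nu$ being equal, such that
the following hold.
\begin{enumerate}
\item[(a)] $\CT_\nu$ is finitely generated over $\CA_\nu$, and
$\CT_\nu=\CA_\nu$ if $n\le1$.
\item[(b)] $\CT_\nu$ is free over $\CO_\nu$.
\item[(c)] Suppose $\nu=\nu'+\nu''$, let $n'$ be the height of $\nu'$, and
put $\Delta=\prod_{a\le n'<b}(x_a-x_b)$. There is an isomorphism of
$R_{\nu'}\otimes R_{\nu''}$-modules
\[
(e_{\nu',\nu''}\CT_\nu)[\Delta\inverse]\cong
(\CT_{\nu'}\otimes\CT_{\nu''})[\Delta\inverse],
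\]
under which $\CA_\nu$ acts through the factorization homomorphism
$\CA_\nu\to(\CA_{\nu'}\otimes\CA_{\nu''})[\Delta\inverse]$.
\end{enumerate}
\end{theorem}

For an $R_\nu$-module $L$, define
\[
\CM(L)=L\otimes_{R_\nu}\CT_\nu .
\]
This is a finitely generated $\CA_\nu$-module. It is killed by a power of
the ideal of $0$ in $\CO_\nu$, because $L$ is. Hence it is a coherent
sheaf on $Z^\nu$ supported on $F^\nu$. Let $m_Y(L)$ be its length at the
generic point of the MV cycle $Y$, and set
\[
\cyc(L)=\sum_Ym_Y(L)\,[Y]\ \in H_{2n}(F^\nu).
\]
The next two theorems are proved in \S4 and \S5.

\begin{theorem}\label{mult}
Let $L'$ and $L''$ be modules for $R_{\nu'}$ and $R_{\nu''}$.
\begin{enumerate}
\item[(a)] The functor $\CM$ is exact, so $\cyc$ is defined on $\CK$.
\item[(b)] $\cyc(L'\circ L'')=\cyc(L')*\cyc(L'')$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{supp}
If $Le(i*)=0$ and $m_Y(L)\ne0$, then $\partial_ib_Y=0$.
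\end{theorem}

These statements combine to give the main result.

\begin{theorem}\label{main}
For every $R_\nu$-module $L$ we have $b_L=\sum_Ym_Y(L)\,b_Y$. In
particular, every element of the dual canonical basis of $\BBC[N]$ is a
linear combination of elements of the MV basis with non-negative integer
coefficients.
\end{theorem}

\begin{proof}
By Theorems \ref{klr}(a), \ref{bkk}, and \ref{mult}, the map
$\Phi=\beta\circ\cyc\circ\ch\inverse$ is a graded algebra endomorphism of
$\BBC[N]$. If $L$ is the one-dimensional $R_{\alpha_i}$-module, then
$\CM(L)=\BBC[F^{\alpha_i}]$ by Theorem \ref{bimod}(a), and so
$\Phi(\zeta_i)=\zeta_i$. By Theorems \ref{klr}(b) and \ref{supp}, $\Phi$
maps $\ker\partial_i$ into itself. Lemma \ref{rigid} now shows that
$\Phi$ is the identity.
\end{proof}

The embedding of $V(\lambda)$ in $\BBC[N]$ given by the matrix
coefficients in (\ref{bY}) is compatible with both bases
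\cite[\S\S2, 6]{BKK}. This gives part (a) of the following corollary.
Part (b) is the transpose of Theorem \ref{main}.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item[(a)] In each simple module $V(\lambda)$, the elements of the dual
canonical basis are non-negative integer combinations of the classes of
MV cycles.
\item[(b)] Each element of the basis of $U(\fn)$ dual to the MV basis is a
non-negative integer combination of elements of the canonical basis.
\end{enumerate}
\end{corollary}

\section{Construction and Factorization of $\CT_\nu$}

\subsection*{Coordinates}
Fix $\bi$ in $I^\nu$, and call $i_a$ the \emph{colour} of the index $a$.
Write $a\to b$ if there is an arrow $i_a\to i_b$. The word $\bi$
determines a finite, flat map $\BBA^n\to\BBA^\nu$. Put
$\widetilde Z=Z^\nu\times_{\BBA^\nu}\BBA^n$. Where the $x_a$ are distinct,
factorization shows that
\begin{equation}\label{chi}
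\chi_i(\phi)=\sum_{i_a=i}\frac{v_a}{t-x_a},
\end{equation}
and that the residues $v_1,\dots,v_n$ identify the fibres of
$\widetilde Z\to\BBA^n$ with $(\BBC^*)^n$. Since $\pi$ is flat,
$\BBC[\widetilde Z]$ is a subring of
\[
\CE_\bi=K[v_1^{\pm1},\dots,v_n^{\pm1}].
\]
Define $u_a$ by
\begin{equation}\label{uv}
v_a=u_a\prod_{b\ne a}h_{i_ai_b}(x_a-x_b).
\end{equation}
We write elements of $\CE_\bi$ as $f=\sum_{z\in\BBZ^n}f_zu^z$. The
\emph{support} of $f$ is the set of $z$ with $f_z\ne0$. The standard basis
of $\BBZ^n$ is denoted by $\varepsilon_1,\dots,\varepsilon_n$.

For $q$ in $\BBR^n$ put $m_{ab}(q)=\max(0,\lceil q_a-q_b\rceil)$. For $p$
in $\BBR^n$, define $\CT(p)$ to be the set of all $f$ in $\CE_\bi$ that
satisfy the following three conditions.
\begin{enumerate}
\item[(T1)] The coefficients $f_z$ have poles only along hyperplanes
$x_a=x_b$ with $i_a=i_b$.
\item[(T2)] If $a\to b$, then $f_z$ vanishes to order at least
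$m_{ab}(z-p)$ along $x_a=x_b$, for every $z$.
\item[(T3)] If $a\ne b$ and $i_a=i_b$, then $f$ lies in the ring
\[
\CB_{ab}=P_{(x_a-x_b)}\Big[u_1^{\pm1},\dots,u_n^{\pm1},\
\frac{u_a-u_b}{x_a-x_b}\Big].
\]
\end{enumerate}
Clearly $\CT(0)$ is a ring, $\CT(p)$ is a $\CT(0)$-module, and
$u^z\CT(p)=\CT(p+z)$. Also, $\CT(p)$ depends only on the integers
$\lfloor p_a-p_b\rfloor$ with $a\to b$.

\begin{lemma}\label{rescale}
Suppose that $g_1,\dots,g_n$ are units in $P_{(x_a-x_b)}$, and that
$g_a\equiv g_b$ modulo $x_a-x_b$ if $i_a=i_b$. Then the conditions imposed
along $x_a=x_b$ do not change when each $u_k$ is replaced by $g_ku_k$.
\end{lemma}

\begin{proof}
This is clear for (T1) and (T2). For (T3) it follows from
$g_au_a-g_bu_b=g_a(u_a-u_b)+(g_a-g_b)u_b$.
\end{proof}

The next description of $\widetilde Z$ is implicit in the proof of
\cite[Theorem 3.1]{BFN}.

\begin{lemma}\label{ring}
$\BBC[\widetilde Z]=\CT(0)$.
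\end{lemma}

\begin{proof}
Suppose first that $n=2$, and write $\xi=x_1-x_2$. If $i_1$ and $i_2$ are
distinct and not adjacent, both rings are $P[u_1^{\pm1},u_2^{\pm1}]$.

If $i_1=i_2$, a point of $\widetilde Z$ is a fraction
$r(t)/(t-x_1)(t-x_2)$ with $\deg r\le1$ and $r(x_1)r(x_2)\ne0$. We have
$u_a=r(x_a)$, so the coordinate ring is
$P[u_1^{\pm1},u_2^{\pm1},(u_1-u_2)/\xi]$, which is $\CT(0)$.

If $i_1\to i_2$, a point of $\widetilde Z$ is a unitriangular $3\times3$
matrix with entries $v_1/(t-x_1)$ and $v_2/(t-x_2)$ above the diagonal and
$w/(t-x_1)$ in the corner, where $v_1v_2=\xi w$ and $w\ne0$. Here
$v_1=\xi u_1$, $v_2=u_2$, and $w=u_1u_2$. So the coordinate ring is spanned
over $P$ by the elements $\xi^{\max(0,z_1-z_2)}u^z$, and again it is
$\CT(0)$.

In general, $\BBC[\widetilde Z]$ is flat over $P$, so it is the
intersection of its localizations at the height one primes of $P$. At a
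prime not of the form $(x_a-x_b)$, the localization is the ring of Laurent
polynomials in the $u_k$ over the local ring. At $(x_a-x_b)$,
factorization, which preserves the $v_k$, reduces the computation to the
case $n=2$. By (\ref{uv}), this reduction changes the $u_k$ by units as in
Lemma \ref{rescale}.
\end{proof}

\begin{lemma}\label{demazure}
Suppose that $a\ne b$, $i_a=i_b$, and $p_a-p_b=k$ is an integer. For $f$ in
$\CE_\bi$, let $s(f)$ be obtained by interchanging the indices $a$ and $b$
and then multiplying by $(u_a/u_b)^k$. If $f$ is in $\CT(p)$, then so is
$(f-s(f))/(x_a-x_b)$.
\end{lemma}

\begin{proof}
On exponents, $s$ acts as the orthogonal reflection in the hyperplane
$q_a-q_b=k$, which contains $p$. Thus $s(z)-p$ is obtained from $z-p$ by
interchanging two coordinates of the same colour, and so $s$ preserves
$\CT(p)$. Division by $x_a-x_b$ does not affect the conditions along other
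hyperplanes. Finally, the transposition of $a$ and $b$ acts trivially on
$\CB_{ab}/(x_a-x_b)$, as one sees on generators, and $u_a/u_b=1$ in this
quotient. Hence $f-s(f)$ lies in $(x_a-x_b)\CB_{ab}$.
\end{proof}

\subsection*{Proof of Theorem \ref{bimod}(a)}
Define $\CT_\bi=\CT(p)$, for any $p$ with $p_1>\dots>p_n>p_1-1$. For this
module the order of vanishing in (T2) is
\begin{equation}\label{orders}
\max(0,z_a-z_b)\ \text{ if $a<b$},\qquad
\max(0,z_a-z_b+1)\ \text{ if $a>b$}.
\end{equation}
Put
\[
\CT_\nu=\bigoplus_{\bi\in I^\nu}\CT_\bi\ \subseteq\
\CE=\bigoplus_{\bi\in I^\nu}\CE_\bi .
\]
The group $S_n$ acts on the ring $\CE$ by permuting the $x_a$, the $v_a$,
and the letters of the words. It then permutes the $u_a$ as well. Thus
$R_\nu$ acts on $\CE$.

We check that $\psi_k$ preserves $\CT_\nu$. If $i_k=i_{k+1}$, then
$\psi_kf=(f-s_kf)/(x_k-x_{k+1})$ for $f$ in $\CT_\bi$. We may take
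$p_k=p_{k+1}$ without changing $\CT_\bi$, and then Lemma \ref{demazure}
applies. If $i_k\ne i_{k+1}$, then $s_k$ is a relabelling, and by
(\ref{orders}) only the condition along $x_k=x_{k+1}$ can change. It
becomes stronger only if $i_k\to i_{k+1}$, and then by at most one order
of vanishing. This is supplied by the factor $x_k-x_{k+1}$ in (\ref{psi}).

Functions on $Z^\nu$ give $S_n$-invariant elements of $\CE$, so
multiplication by them commutes with $R_\nu$. By Lemma \ref{ring} and
(\ref{orders}), $\CT_\bi$ is an ideal in $\BBC[\widetilde Z]$, and this
ring is finite over $\CA_\nu$. Hence $\CT_\nu$ is a finitely generated
$\CA_\nu$-module. It equals $\CA_\nu$ when $n\le1$.

\subsection*{Proof of Theorem \ref{bimod}(b)}
Since $P$ is free over $\CO_\nu$, it suffices to show that each $\CT_\bi$
is free over $P$. We may choose $p$ so that $1,p_1,\dots,p_n$ are linearly
independent over $\BBQ$. Then the points of $\BBZ^n$ have distinct
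Euclidean distances from $p$. For $f\ne0$, the \emph{leading exponent} of
$f$ is the point $z$ of its support that is farthest from $p$, and $f_z$
is its \emph{leading coefficient}. For $q$ in $\BBR^n$, define
\[
d(q)=\prod_{a\to b}(x_a-x_b)^{m_{ab}(q)}
\prod_{a<b,\ i_a=i_b}(x_a-x_b)^{-\lfloor|q_a-q_b|\rfloor}.
\]

\begin{proposition}\label{leading}
Suppose $z$ is in $\BBZ^n$.
\begin{enumerate}
\item[(a)] If $f$ is in $\CT(p)$ and has leading exponent $z$, then $f_z$
is in $P\,d(z-p)$.
\item[(b)] There is an element $f^{(z)}$ of $\CT(p)$ with leading exponent
$z$ and leading coefficient $\pm d(z-p)$.
\end{enumerate}
\end{proposition}

A ball contains only finitely many lattice points. So it follows from the
proposition, by induction on the leading exponent, that the elements
$f^{(z)}$ form a $P$-basis of $\CT(p)$. This proves Theorem
\ref{bimod}(b).

\begin{proof}[Proof of Proposition \ref{leading}]
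(a) By (T1) and (T2), we only have to bound the pole of $f_z$ along
$x_a=x_b$ when $i_a=i_b$. Put $\delta=(z-p)_a-(z-p)_b$. The point
$z-j(\varepsilon_a-\varepsilon_b)$ is at most as far from $p$ as $z$ if
and only if $j^2\le j\delta$. Hence the support of $f$ meets the line
$z+\BBZ(\varepsilon_a-\varepsilon_b)$ in a subset of
$\lfloor|\delta|\rfloor+1$ consecutive points.

The ring $\CB_{ab}$ is graded by
$\BBZ^n/\BBZ(\varepsilon_a-\varepsilon_b)$. So the part of $f$ on this
line is $u^z$ times an element of
$P_{(x_a-x_b)}[\tau^{\pm1},(\tau-1)/(x_a-x_b)]$, where $\tau=u_a/u_b$. By
Lemma \ref{poles}, $f_z$ has a pole of order at most
$\lfloor|\delta|\rfloor$, as required.

(b) For $0<r\le1$, let $p(r)=z+r(p-z)$, and let $B(r)$ be the closed ball
with centre $p(r)$ that has $z$ on its boundary. If $r<r'$, then
$B(r)\setminus\{z\}$ lies in the interior of $B(r')$.

Call the hyperplanes $q_a-q_b=k$, with $k$ an integer, \emph{walls}. By
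the choice of $p$, the point $p(r)$ lies on a wall for only finitely many
$r$, never lies on two walls, and does not lie on a wall when $r=1$. We
claim that whenever $p(r)$ is not on a wall, there is an $f$ in
$\CT(p(r))$ such that $f_z=\pm d(z-p(r))$ and all other points in the
support of $f$ are in the interior of $B(r)$. The case $r=1$ is (b).

For small $r$, the function $d(z-p(r))$ is a polynomial, and we take
$f=d(z-p(r))u^z$. As $r$ increases, the same $f$ serves until $p(r)$
crosses a wall $q_a-q_b=k$, say at $r=r_0$. If $i_a$ and $i_b$ are distinct
and not adjacent, then nothing changes. Two cases remain.

Suppose $a\to b$. If $p(r)_a-p(r)_b$ is decreasing, then each of the
numbers $m_{ab}(z'-p(r))$ increases by at most one, and $m_{ab}(z-p(r))$
increases by exactly one. We replace $f$ by $(x_a-x_b)f$. If
$p(r)_a-p(r)_b$ is increasing, then none of these numbers increases, and
$m_{ab}(z-p(r))$ remains zero. We keep $f$.

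Suppose $i_a=i_b$. Then $\CT(p(r))$ is constant for $r$ near $r_0$. We
apply Lemma \ref{demazure} at the point $p(r_0)$ and replace $f$ by
$(f-s(f))/(x_a-x_b)$. The reflection $s$ preserves $B(r_0)$, so the new
support lies in $B(r_0)$. The point $s(z)$ is different from $z$ and lies
on the boundary of $B(r_0)$, so it is not in the support of $f$. Therefore
the new coefficient of $u^z$ is $f_z/(x_a-x_b)$. Up to sign, this is the
value of $d(z-p(r))$ after the crossing.

In each case the claim holds for $r$ slightly larger than $r_0$. This
completes the proof.
\end{proof}

\subsection*{Proof of Theorem \ref{bimod}(c)}
Let $\bi=\bi'\bi''$, and divide the indices into the two blocks $a\le n'$
and $a>n'$. Factorization preserves the coordinates $x_a$ and $v_a$. Using
these coordinates, we view $\CT_{\bi'}\otimes\CT_{\bi''}$ as a subset of
$\CE_\bi$. This is compatible with the actions of
$R_{\nu'}\otimes R_{\nu''}$ and with the factorization homomorphism. It
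remains to show that
\begin{equation}\label{fact}
(\CT_{\bi'}\otimes\CT_{\bi''})[\Delta\inverse]=\CT_\bi[\Delta\inverse].
\end{equation}

The right-hand side consists of the $f$ that satisfy (T1), (T2), and (T3)
along all hypersurfaces not contained in $\Delta=0$. The variables used to
define $\CT_{\bi'}$ and $\CT_{\bi''}$ are $g_au_a$, where $g_a$ is the
product of the $h_{i_ai_b}(x_a-x_b)$ over all $b$ in the block not
containing $a$. The $g_a$ are units in $P[\Delta\inverse]$. If $a$ and $b$
have the same colour and lie in the same block, then $g_a\equiv g_b$ modulo
$x_a-x_b$. By Lemma \ref{rescale}, the left-hand side of (\ref{fact}) is
contained in the right-hand side.

Now write $p=(p',p'')$ and $z=(z',z'')$, and choose $f^{(z')}$ in
$\CT_{\bi'}$ and $f^{(z'')}$ in $\CT_{\bi''}$ as in Proposition
\ref{leading}(b). Since $|z-p|^2=|z'-p'|^2+|z''-p''|^2$, their product has
leading exponent $z$. Its leading coefficient is $d(z-p)$ times a unit of
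$P[\Delta\inverse]$. By Proposition \ref{leading}(a), these products
generate $\CT_\bi[\Delta\inverse]$ over $P[\Delta\inverse]$. This proves
(\ref{fact}) and completes the proof of Theorem \ref{bimod}.

\section{Specialization and Convolution}

\subsection*{Proof of Theorem \ref{mult}(a)}
It suffices to show that for every $R_\nu$-module $L$ we have
\begin{equation}\label{tor}
\Tor^{R_\nu}_k(L,\CT_\nu)=0\quad\text{for $k>0$.}
\end{equation}
Take a projective resolution of $L$ as in Theorem \ref{klr}(c) and tensor
it with $\CT_\nu$. The result is a complex of length at most $n$. Its terms
are direct summands of finite sums of copies of $\CT_\nu$, so they are
projective over $\CO_\nu$ by Theorem \ref{bimod}(b). Its homology groups
are killed by a power of the ideal of $0$ in $\CO_\nu$, because $L$ is.
Since $\CO_\nu$ is a polynomial ring in $n$ variables, (\ref{tor}) follows
from Lemma \ref{acyclic}.

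\subsection*{Proof of Theorem \ref{mult}(b)}
We use the deformation of a convolution product by a spectral parameter,
as in \cite{KKK}. The translation $x_k\mapsto x_k+s$ fixes the elements
(\ref{psi}). So we may make $L''[s]=L''\otimes\BBC[s]$ a right
$R_{\nu''}$-module by letting $x_k$ act as $x_k+s$ and letting the other
generators act as before. With $\nu=\nu'+\nu''$, define
\[
\mathbf L=(L'\otimes L''[s])\otimes_{R_{\nu'}\otimes R_{\nu''}}
e_{\nu',\nu''}R_\nu
\qquad\text{and}\qquad
\CG=\mathbf L\otimes_{R_\nu}\CT_\nu .
\]
Then $\mathbf L$ is free of finite rank over $\BBC[s]$, and $\CG$ is a
coherent sheaf on $Z^\nu\times\BBC$. Up to nilpotent operators, $\CO_\nu$
acts on $\mathbf L$ by evaluation at the divisor
$\nu'\cdot0+\nu''\cdot s$. Therefore $\CG$ is supported on $\CZ$.

Consider first the special fibre. There is an exact sequence
\[
0\longrightarrow\mathbf L\xrightarrow{\ s\ }\mathbf L\longrightarrow
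L'\circ L''\longrightarrow0 .
\]
By (\ref{tor}), multiplication by $s$ is injective on $\CG$, and
$\CG/s\CG=\CM(L'\circ L'')$.

Next invert $s$. Each factor $x_a-x_b$ of $\Delta$ acts on
$L'\otimes L''[s^{\pm1}]$ as $-s$ plus a nilpotent operator. So $\Delta$,
which is central in $R_{\nu'}\otimes R_{\nu''}$, acts invertibly. By
Theorem \ref{bimod}(c),
\begin{align*}
\CG[s\inverse]
&=(L'\otimes L''[s^{\pm1}])\otimes_{R_{\nu'}\otimes R_{\nu''}}
(e_{\nu',\nu''}\CT_\nu)[\Delta\inverse]\\
&\cong\CM(L')\otimes
\big(L''[s^{\pm1}]\otimes_{R_{\nu''}}\CT_{\nu''}\big).
\end{align*}
Conditions (T1), (T2), and (T3) are invariant under translation of all the
$x_k$. Hence the second factor is the family of translates of $\CM(L'')$
by $s$. Thus, under the identification of $\CZ^*$ with
$F^{\nu'}\times F^{\nu''}\times\BBC^*$, the sheaf $\CG$ has length
$m_{Y'}(L')\,m_{Y''}(L'')$ at the generic point of
$Y'\times Y''\times\BBC^*$.

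Applying Lemma \ref{limit} to $\CG$, we obtain
\begin{align*}
\cyc(L'\circ L'')
&=\sum_{Y',Y''}m_{Y'}(L')\,m_{Y''}(L'')\,
\lim\,[Y'\times Y''\times\BBC^*]\\
&=\cyc(L')*\cyc(L'').
\end{align*}
This completes the proof of Theorem \ref{mult}.

\section{Supports}

In this section we prove Theorem \ref{supp}. Fix $i$ in $I$. For $d\ge0$,
let $\chi_{i,d}$ in $\CA_\nu$ be the coefficient of $t^{-d-1}$ in the
expansion of $\chi_i(\phi)$ at infinity. By (\ref{chi}), it acts on
$\CE_\bi$ as multiplication by $\sum_{i_a=i}x_a^dv_a$. We first express
this operator in terms of $R_\nu$.

Let $c=s_1s_2\dotsm s_{n-1}$, so that $c(x_n)=x_1$ and $c(x_j)=x_{j+1}$ for
$j<n$. In the smash product $\CE\#S_n$, put
\[
\sigma=u_1c=c\,u_n\qquad\text{and}\qquad\gamma=x_1^d\,e(i*)\,\sigma .
\]
The operator $\sigma$ preserves $\CT_\nu$. Indeed, if $\CT_\bi=\CT(p)$,
then $u_n\CT_\bi=\CT(p+\varepsilon_n)$, and
$p_n+1>p_1>\dots>p_{n-1}>p_n$. So $c$ carries $u_n\CT_\bi$ to the module
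for the word $(i_n,i_1,\dots,i_{n-1})$.

When there is only one colour, the identity in the next lemma is a version
of Peterson's formula for minuscule elements in the affine nil Hecke ring
(see \cite{LS}).

\begin{lemma}\label{central}
For $1\le r\le n$, put
$C_r=\psi_{r-1}\dotsm\psi_1\,\gamma\,\psi_{n-1}\dotsm\psi_r$. Then
$\chi_{i,d}=C_1+\dots+C_n$ in $\CE\#S_n$.
\end{lemma}

\begin{proof}
Let $\delta_k$ be the sum of the $e(\bi)$ with $i_k=i_{k+1}$. By
(\ref{psi}),
\[
\psi_kx_k=x_{k+1}\psi_k+\delta_k\qquad\text{and}\qquad
\psi_kx_{k+1}=x_k\psi_k-\delta_k,
\]
and $\psi_k$ commutes with the other variables. Moreover,
$\gamma x_n=x_1\gamma$, $\gamma x_j=x_{j+1}\gamma$ for $j<n$, and
$\gamma\psi_j=\psi_{j+1}\gamma$ for $j<n-1$.

For $j\ne r$, let $C_{r,j}$ be obtained from $C_r$ by replacing
$\psi_{j-1}$ by $\delta_{j-1}$ if $j>r$, and by replacing $\psi_j$ by
$\delta_j$ if $j<r$. The relations above give
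\[
[C_r,x_j]=-C_{r,j}\quad(j\ne r)\qquad\text{and}\qquad
[C_r,x_r]=\sum_{j\ne r}C_{r,j}.
\]
We claim that $C_{r,j}=C_{j,r}$. For $r<j$ we have
\begin{align*}
C_{r,j}&=(\psi_{r-1}\dotsm\psi_1)\,\gamma\,(\psi_{n-1}\dotsm\psi_j)\,
\delta_{j-1}\,(\psi_{j-2}\dotsm\psi_r),\\
C_{j,r}&=(\psi_{j-1}\dotsm\psi_{r+1})\,\delta_r\,
(\psi_{r-1}\dotsm\psi_1)\,\gamma\,(\psi_{n-1}\dotsm\psi_j).
\end{align*}
Multiply both expressions on the right by $e(\bi)$. Both products vanish
unless $i_r=i_j=i$, and in that case the factors $\delta_{j-1}$ and
$\delta_r$ may be omitted. Moving $\psi_{j-2}\dotsm\psi_r$ to the left then
turns the first product into the second. This proves the claim.

It follows that $C=\sum_rC_r$ commutes with every $x_j$. Write
$C=\sum_wg_ww$ with $g_w$ in $\CE$. Then $g_w(x_{w(j)}-x_j)=0$ for all $j$,
and so $C=g_1$. To compute $g_1$, expand each $\psi_k$ using (\ref{psi}).
The $n$-cycle $c$ is not a product of fewer than $n-1$ transpositions.
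Hence the only term of $C_r$ that contributes is the one in which $s_k$ is
chosen from every factor $\psi_k$. On $\CE_\bi$ this term is zero unless
$i_r=i$, and then it is
\[
x_r^d\,u_r\prod_{b\ne r}h_{i_ri_b}(x_r-x_b)=x_r^dv_r .
\]
Summing over $r$ gives $\chi_{i,d}$.
\end{proof}

\begin{lemma}\label{vanish}
If $\chi_i(\phi)=0$ for every $\phi$ in the MV cycle $Y$, then
$\partial_ib_Y=0$.
\end{lemma}

\begin{proof}
Each $\phi$ in $Y$ is a polynomial map in $t\inverse$, of bounded degree,
with values in $\ker\chi_i$. The subgroup $\ker\chi_i$ is generated by the
positive root subgroups other than the one for the $i$th simple root. Let
$\lambda$ be a large multiple of the sum of the fundamental weights other
than the $i$th. Then $t^\lambda\phi\,t^{-\lambda}$ lies in
$\check N_+[[t]]$ for all $\phi$ in $Y$, and so
$t^\lambda Y\subseteq\Gr^\lambda$. By (\ref{bY}),
\[
(\partial_ib_Y)(g)=\langle v_\lambda^*,\,e_i\,g\cdot v_{Y,\lambda}\rangle .
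\]
This is zero, because $\lambda-\alpha_i$ is not a weight of $V(\lambda)$.
\end{proof}

\subsection*{Proof of Theorem \ref{supp}}
Suppose that $Le(i*)=0$. For $l$ in $L$ and $f$ in $\CT_\nu$, the elements
$\sigma\psi_{n-1}\dotsm\psi_rf$ lie in $\CT_\nu$. So by Lemma
\ref{central},
\[
l\otimes\chi_{i,d}f=\sum_r
l\,\psi_{r-1}\dotsm\psi_1\,x_1^d\,e(i*)\otimes
\sigma\psi_{n-1}\dotsm\psi_rf=0
\]
in $\CM(L)$. Thus every $\chi_{i,d}$ annihilates $\CM(L)$. If
$m_Y(L)\ne0$, then all the $\chi_{i,d}$ vanish on $Y$, so $\chi_i(\phi)=0$
for every $\phi$ in $Y$. Now Lemma \ref{vanish} gives $\partial_ib_Y=0$.
This proves Theorem \ref{supp}, and with it Theorem \ref{main}.

\appendix
\section{Poles, Limits, and Derivations}

This appendix contains the general facts used above. The second is a form
of the acyclicity lemma of Peskine and Szpiro.

\begin{lemma}\label{poles}
Let $D$ be a discrete valuation ring with uniformizer $\xi$. Suppose that
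$g$ is in $D[\tau^{\pm1},(\tau-1)/\xi]$ and involves at most $m+1$
consecutive powers of $\tau$. Then $\xi^mg$ is in $D[\tau^{\pm1}]$.
\end{lemma}

\begin{proof}
Expand Laurent polynomials in $\tau$ as power series in $\tau-1$. Those
whose $j$th coefficient lies in $\xi^{-j}D$ for every $j$ form a ring. This
ring contains $D$, $\tau^{\pm1}$, and $(\tau-1)/\xi$. After multiplying by
a power of $\tau$, we may assume that $g$ is a polynomial of degree at most
$m$. Then $g=\sum_{j\le m}g_j(\tau-1)^j$ with $g_j$ in $\xi^{-j}D$.
\end{proof}

\begin{lemma}\label{acyclic}
Let $\CO$ be a polynomial ring over $\BBC$ in $n$ variables and let $\fm$
be a maximal ideal. Suppose that $0\to C_n\to\dots\to C_0\to0$ is a complex
of projective $\CO$-modules whose homology is killed by a power of $\fm$.
Then $H_k(C)=0$ for $k>0$.
\end{lemma}

\begin{proof}
Otherwise, take the largest $k>0$ with $H_k(C)\ne0$, and let $M$ be the
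cokernel of $C_{k+1}\to C_k$. Then $M$ has projective dimension at most
$n-k$, so $\Tor_n^{\CO}(\CO/\fm,M)=0$. By the Koszul complex, this group is
the submodule of $M$ killed by $\fm$. That submodule is non-zero, because
$M$ contains $H_k(C)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{limit}
Let $X$ be a scheme of finite type over $\BBC$ and let $s$ be a regular
function on $X$. Let $\CG$ be a coherent sheaf on $X$, with support of
dimension at most $n+1$, on which $s$ is injective. Then the
$n$-dimensional cycle of $\CG/s\CG$ is the specialization of the
$(n+1)$-dimensional cycle of the restriction of $\CG$ to $s\ne0$.
\end{lemma}

\begin{proof}
No component of the support of $\CG$ lies in $s=0$. Localize at the generic
point of an $n$-dimensional component of the support of $\CG/s\CG$. We
obtain a finitely generated module $M$ over a one-dimensional local ring
$A$, and $s$ is injective on $M$. By \cite[Lemma A.2.7]{Fu},
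\[
\operatorname{length}(M/sM)=\sum_{\mathfrak p}
\operatorname{length}(M_{\mathfrak p})\cdot
\operatorname{length}\big(A/(\mathfrak p+sA)\big),
\]
where $\mathfrak p$ runs over the minimal primes in the support of $M$. The
right-hand side is the multiplicity of the chosen component in the
specialized cycle.
\end{proof}

\begin{lemma}\label{rigid}
Let $\Phi$ be a graded algebra endomorphism of $\BBC[N]$. Suppose that
$\Phi(\zeta_i)=\zeta_i$ and $\Phi(\ker\partial_i)\subseteq\ker\partial_i$
for every $i$ in $I$. Then $\Phi$ is the identity.
\end{lemma}

\begin{proof}
The derivation $\partial_i$ is locally nilpotent and $\partial_i\zeta_i=1$.
So $\BBC[N]$ is a polynomial ring in $\zeta_i$ over $\ker\partial_i$, and
$\partial_i$ is differentiation with respect to $\zeta_i$. The hypotheses
therefore imply that $\Phi$ commutes with $\partial_i$.

Suppose that $f$ is in $\BBC[N]_\nu$ with $\nu\ne0$, and that $\Phi$ is the
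identity in all degrees of smaller height. Then
$\partial_i(\Phi(f)-f)=0$ for every $i$. The $e_i$ generate $\fn$, so
$\Phi(f)-f$ is constant. It has degree $\nu$, so it is zero. The lemma
follows by induction on the height.
\end{proof}

\end{document}
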